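\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
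\newtheorem*{remark*}{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}

\title[A converse theorem for mock theta functions]{Eulerian series and a converse theorem for Ramanujan's mock theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F37, 11P82, 33D15, 05A16}
\keywords{Eulerian series; mock theta functions; asymptotic expansions; quantum dilogarithm; unbounded denominators}

\begin{abstract}
In his last letter to Hardy, Ramanujan asked about the $q$-series in Eulerian form whose asymptotic expansions ``close'' at every root of unity. He claimed that their singularities need not be those of a theta function, and he called the exceptions mock theta functions. Zwegers showed that Ramanujan's examples are mock modular forms, and Griffin, Ono, and Rolen showed that mock modular forms behave as Ramanujan required. We prove the converse. If any polynomial in Eulerian series closes at every root of unity, then its exponential singularities are those of a finite sum of mock modular forms on congruence subgroups, multiplied by powers of $q$ and of the Eisenstein series $E_2$. No relation between the expansions at different roots of unity is assumed.
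\end{abstract}

\maketitle

\section{Introduction and statement of results}

Many generating functions for partitions and unimodal sequences are $q$-hypergeometric, and their coefficients are governed by their singularities at roots of unity. For a modular form, finitely many of these singularities determine all the others. For a general series no such law is apparent. In this paper we show that a law is forced as soon as each singularity, taken by itself, has a simple shape.

We write $e(u):=e^{2\pi i u}$ and $q^b:=e(b\tau)$, with $\tau$ in the upper half-plane $\HH$, and we put $(a)_n=(a;q)_n:=\prod_{j=0}^{n-1}(1-aq^j)$. An {\it Eulerian series} is a sum
\begin{equation}\label{E:Euler}
\sum_{n\ge0}w^nq^{\lambda n^2}\,
\frac{(x_1;q^{d_1})_n\cdots(x_r;q^{d_r})_n}{(y_1;q^{e_1})_n\cdots(y_s;q^{e_s})_n}
\end{equation}
with nonvanishing denominators, in which $\lambda,d_i,e_j$ are positive rational numbers and each of $w,x_i,y_j$ is a root of unity times a rational power of $q$. Let $\sE$ be the algebra generated by all Eulerian series over the field $\K:=\bigcup_N\C(q^{1/N})$. By classical identities, $\sE$ contains all eta-quotients, the unary theta and false theta functions, and Ramanujan's mock theta functions. It also contains the generating functions for Wright's stacks and shifted stacks, which are surveyed by Bringmann and Mahlburg in \cite{BM}.

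We say that $f\in\sE$ is {\it closed} if for every $x\in\Q$ there is a finite sum such that
\begin{equation}\label{E:closed}
f(x+it)=\sum_j t^{-k_j}h_j(t)\,e^{a_j/t}+O\left(t^{-C}\right)\qquad\text{as }t\to0^+,
\end{equation}
where $\re a_j>0$, $k_j\in\frac12\Z$, and the $h_j$ are entire. All of these data, including $C$, may depend on $x$ in an arbitrary manner. We say that $f$ is {\it tame} if the sum is empty for every $x$, that is, if $f$ has no exponential singularity at any root of unity.

The terminology comes from Ramanujan's last letter to Hardy \cite{Wat}. He noted that at $q=e^{-t}$ the partition generating function behaves like $\sqrt{t/2\pi}\exp(\frac{\pi^2}{6t}-\frac{t}{24})$, where the series in the exponent terminates. He asserted that this fails for the series $\sum q^{n(n+1)/2}/(q)_n^2$, which counts shifted stacks with summits (see \cite{BM,Zhou}). He then asked whether an Eulerian series that closes at every root of unity must be the sum of a theta function and a trivial function. His answer was negative, and he named the exceptions mock theta functions.

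In the usual formalization \cite{AH,GOR}, one requires that for each root of unity there be a weakly holomorphic modular form $G$ and a rational number $b$ such that $f-q^bG$ is radially bounded there. Every such $f$ is closed in our sense. Table \ref{Tab} lists some examples, in which $E_2$ is the quasimodular Eisenstein series of weight $2$.

\begin{table}[h]
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l||c|c|}\hline
Series & Closed & Known structure\\ \hline\hline
$\sum q^{n^2}/(q)_n^2$, \ $\sum q^{n^2}/(q)_n$ & yes & modular\\ \hline
$\sum q^{n^2}/(-q)_n^2$ & yes & mock modular \cite{Wat,Zw}\\ \hline
$E_2/(q)_\infty$ & yes & quasimodular\\ \hline
$\sum(-1)^nq^{n(n+1)/2}/(q)_\infty^2$ & no & false theta times modular \cite{Wri}\\ \hline
$\sum q^{n(n+1)/2}/(q)_n^2$ & no (asserted) & not modular \cite{BM,Zag}\\ \hline
\end{tabular}
\medskip
\caption{Some elements of $\sE$. Powers of $q$ are ignored in the last column.}\label{Tab}
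\end{table}

Zwegers \cite{Zw} showed that Ramanujan's examples are, up to powers of $q$, {\it mock modular forms}. By this we mean holomorphic parts of harmonic Maass forms of weight in $\frac12\Z$ on congruence subgroups, with cuspidal or zero shadow \cite{BFOR,BF}. Griffin, Ono, and Rolen \cite{GOR} proved that mock modular forms with nonzero shadow satisfy Ramanujan's conditions.

In the other direction, Rhoades \cite{Rho} showed that the two notions are not equivalent as they stand. Since Ramanujan's conditions only see singularities, the meaningful question is whether an Eulerian series can have closed singularities that are not those of any mock modular object. As far as we know, this has remained open. Work on Nahm's conjecture, such as \cite{CGZ,HB,Zag}, starts from modularity and extracts necessary conditions from the asymptotics. Here the modularity has to be produced from the asymptotics.

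Our main result answers the question for the whole algebra $\sE$.

\begin{theorem}\label{T:main}
A series $f\in\sE$ is closed if and only if there are mock modular forms $M_1,\dots,M_n$, rational numbers $b_j$, and integers $i_j\ge0$ such that
\[
f-\sum_{j=1}^n q^{b_j}E_2^{\,i_j}M_j
\]
is tame. In particular, if $f$ is closed, then every exponent that genuinely occurs in \eqref{E:closed} is a positive rational multiple of $\pi$.
\end{theorem}

\begin{remark*}
The tame term cannot be omitted, since we may add a false theta function to $f$. The powers of $E_2$ appear because
\[
\frac{1-E_2}{24}=\sum_{n\ge1}\frac{(-1)^{n-1}q^{n(n+1)/2}(1+q^n)}{(1-q^n)^2}
\]
belongs to $\sE$.
\end{remark*}

In Ramanujan's examples, finitely many theta functions account for all the roots of unity. Choi, Lim, and Rhoades \cite{CLR} extended this to mock modular forms in general. Our second result is the corresponding converse, in which $E_2$ disappears.

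\begin{theorem}\label{T:finite}
Let $f\in\sE$. Suppose that there is a finite set of functions $q^bG$, with $b\in\Q$ and $G$ a weakly holomorphic modular form of weight in $\frac12\Z$, such that at each root of unity one of the differences $f-q^bG$ is radially bounded. Then $f$ is the sum of a tame function and finitely many terms $q^{b}M$, with $b\in\Q$ and $M$ mock modular.
\end{theorem}

\begin{remark*}
We record the limits of these statements. The remainder is shown to have polynomial growth, whereas Ramanujan's trivial functions are bounded. We do not claim that the shadows are unary theta functions. Finally, a multiple $q$-hypergeometric sum is covered only if it lies in $\sE$.
\end{remark*}

The proof draws on two earlier developments. The first is the discovery that matrices of $q$-hypergeometric series have modular cocycles that extend across the real axis, due to Garoufalidis and Zagier \cite{GZ} and Garoufalidis and Wheeler \cite{GW}. The second is the unbounded denominators theorem of Calegari, Dimitrov, and Tang \cite{CDT}. The main new step is to show that closed singularities span a finite-dimensional representation of $\SL_2(\Z)$ inside such a cocycle. Integrality then forces this representation to be of congruence type.

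The paper is organized as follows. In Section \ref{S:cocycle} we construct the cocycle for every element of $\sE$, together with the growth estimates that we need. In Section \ref{S:integral} we adapt the theorem of \cite{CDT} to allow logarithms. In Section \ref{S:proof} we study the singularities and prove Theorems \ref{T:main} and \ref{T:finite}.

\section{Transformation laws for Eulerian series}\label{S:cocycle}

In this section we embed each $f\in\sE$ in a matrix with a weak modular transformation law. The use of Faddeev's quantum dilogarithm, and of Laurent expansions at special parameters, follows \cite{GW}. The matrix in Section \ref{S:minus} is a version of the 3D index of \cite{DGG}.

\subsection{Notation and statement}

Let $\Gamma:=\SL_2(\Z)$, with generators $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. We write $\gamma=\left(\begin{smallmatrix}a&*\\c&d\end{smallmatrix}\right)$ and $c=c(\gamma)$. Let $\sM$ be the field of meromorphic functions on $\HH$. We use two subfields, both of which contain $\K$.
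\begin{itemize}
\item $\sF$ is generated over $\C$ by the series in $\bigcup_N\Z((q^{1/N}))$ that converge on $\HH$.
\item $\sK$ consists of the functions that continue to some half-plane $\re\tau>C$ as a quotient of two holomorphic functions of exponential type.
\end{itemize}
A function is {\it moderate} if it is $O(t^{-C})$ at $\tau=it$ as $t\to0^+$. For a Laurent series $G\in\sM((\ve))$ we put $(G\circ\gamma)(\tau,\ve):=G(\gamma\tau,\ve/(c\tau+d))$. The {\it coefficients} of a matrix of such series are the coefficients of the powers of $\ve$ in its entries.

\begin{proposition}\label{P:cocycle}
Let $f\in\sE$. There exist $N\geq1$, a matrix $U\in\GL_n(\sF((\ve)))$ and a row $\ell\in\K^n$, both of period $N$ in $\tau$, a representation $\nu:\Gamma/\Gamma(N)\to\GL_n(\C)$, and a column $\mathbf v\in\C^n$ fixed by $\nu$, such that $\ell U\mathbf v=f+O(\ve)$ and the matrices
\[
\Omega_\gamma:=(U\circ\gamma)\,\nu(\gamma)\,U^{-1}
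\]
have the following properties.
\begin{enumerate}
\item[(i)] The coefficients of $\Omega_T$ lie in $\K$.
\item[(ii)] The coefficients of $\Omega_S$ lie in $\sK$ and continue meromorphically to $\re\tau>0$.
\item[(iii)] The coefficients of $\Omega_{-I}$ are moderate.
\end{enumerate}
\end{proposition}

Note that $\Omega_{\gamma\delta}=(\Omega_\gamma\circ\delta)\,\Omega_\delta$ and $\Omega_{T^N}=I$.

\subsection{Infinite products}

Put
\[
\Pi(u)=\Pi(u;\tau):=(e(u);q)_\infty,\qquad \Theta(u):=\Pi(u)\Pi(\tau-u),\qquad
\sigma(u):=\frac{\Pi(u;\tau)}{\Pi(u/\tau;-1/\tau)}.
\]
The zeros of $\sigma$ are the points $-n\tau-n'$ with $n\ge0$, $n'\ge1$, and its poles are the points $n\tau+n'$ with $n\ge1$, $n'\ge0$. We have
\begin{equation}\label{E:shift}
\sigma(u+\tau)=\frac{\sigma(u)}{1-e(u)},\qquad \sigma(u-1)=\big(1-e(u/\tau)\big)\sigma(u).
\end{equation}
The function $\sigma$ is Faddeev's quantum dilogarithm. It continues to $\tau\notin(-\infty,0]$, and with $\omega:=\sqrt\tau$ it is given by \cite[Appendix A]{AK}
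\begin{equation}\label{E:Fad}
\log\sigma(u)=\int_{\R+i0}\frac{e^{(2u+1-\tau)w/\omega}}{4\sinh(\omega w)\sinh(w/\omega)}\,\frac{dw}{w}
\end{equation}
wherever the integral converges. The residue at $w=0$, multiplied by $-2\pi i$, is
\[
g(u):=-\frac{\pi i(2u+1-\tau)^2}{4\tau}+\frac{\pi i}{12}\left(\tau+\frac1\tau\right).
\]
It follows that $\Theta(u;\tau)/\Theta(u/\tau;-1/\tau)=\sigma(u)\sigma(\tau-1-u)=e^{g(u)}$.

\begin{lemma}\label{L:sigma}
Fix $\alpha\in[0,1)$, $\beta\in(-1,0]$, and $\psi\in\{\frac{3\pi}8,\frac{5\pi}8\}$. Let $\re\tau>0$, let $\delta:=\min(|\omega|,|\omega|^{-1})$, and let $u=\alpha\tau+\beta+\ve+\xi\omega e^{i\psi}$, where $\xi\in\R$ and $|\ve|/\min(1,|\tau|)$ is sufficiently small. Then, uniformly,
\[
\log\sigma(u)=O(\delta^{-2})\quad(\xi\ge0),\qquad \log\sigma(u)=g(u)+O(\delta^{-2})\quad(\xi\le0).
\]
\end{lemma}

\begin{proof}
Rotate the contour in \eqref{E:Fad} to the line $w=ie^{-i\psi}r$. Avoid the origin by a semicircle of radius $\delta$, taken above if $\xi\ge0$ and below if $\xi\le0$. The second choice contributes $g(u)$. In both cases the factor $e^{2i\xi r}$ has modulus at most $1$, and the semicircle contributes $O(\delta^{-2})$. For real $r$, the numbers $\re(\omega w)$ and $\re(w/\omega)$ have the sign of $r$ and are comparable to $|\omega r|$ and $|r/\omega|$. Hence for $|r|\ge\delta$ the integrand is $\ll e^{-c\delta|r|}(1+|\delta r|^{-1})|r|^{-1}$, whose integral is $O(\delta^{-2})$.
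\end{proof}

\begin{lemma}\label{L:real}
Let $\tau=it$ with $t$ small. Then $|\Pi(-\bar w)|=|\Pi(w)|$. If $|w-w'|\ll t$, $\im w\ge-Ct$, and $w$ is at distance $\gg t$ from the zeros of $\Pi$, then $|\Pi(w')/\Pi(w)|\le t^{-C'}$.
\end{lemma}

\begin{proof}
The first claim holds because $q$ is real. The $n$-th factor of the quotient is $1+O\big(t|e(w)|q^n/|1-e(w)q^n|\big)$. The factors with $\im(w+n\tau)\le t$ are bounded in number and in size. For the others, the error terms have sum $\ll\sum_{n\ge1}tq^n/(1-q^n)\ll\log(1/t)$.
\end{proof}

A {\it torsion point} is a function $p=\alpha(p)\tau+\beta(p)$ with $\alpha(p),\beta(p)\in\Q$. Let $w=p+n\ve$, with $p$ a torsion point and $n$ a nonzero integer. The two lemmas, \eqref{E:shift}, and Cauchy's estimate in $\ve$ show that
\begin{equation}\label{E:scalar}
\sigma(w)^{\pm1}\text{ has property (ii)},\qquad \big(\Pi(-w)/\Pi(w)\big)^{\pm1}\text{ has property (iii)}.
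\end{equation}

\subsection{A matrix of $q$-series}

Fix integers $A\ge1$ and $r,s\ge0$, and put $m:=\max(A+r,s)$ and $D:=A+r-s$. For complex parameters $z_1,\dots,z_A$, $a_1,\dots,a_r$, $b_1,\dots,b_s$, and with $x=e(u)$, define
\begin{gather*}
\cA(x):=\prod_l\big(-e(z_l)x\big)\prod_i\big(1-e(a_i)x\big),\qquad \cB(x):=\prod_j\big(1-e(b_j)x\big),\\
W(u):=\frac{\prod_j\Pi(u+b_j)}{\prod_l\Theta(u+z_l)\prod_i\Pi(u+a_i)},\qquad V_k(u):=\frac{x^kW(u)}{\cB(x)},\\
J_k(u):=\sum_{n\ge0}V_k(u+n\tau),\qquad H_k(u):=\sum_{n\in\Z}V_k(u+n\tau).
\end{gather*}
Then $W(u+\tau)=W(u)\cA(x)/\cB(x)$. If $D>0$, then $H_k$ converges, and we introduce further parameters $u_1,\dots,u_m$. If $D\le0$, we put $u_j:=-b_j$, so that the terms of $H_k(u_j)$ with $n<0$ vanish. Let $\p$ be the vector of all parameters, and put
\[
U(\p;\tau):=\begin{pmatrix}W(0)&0\\ \big(J_k(0)\big)_k&\big(H_k(u_j)\big)_{k,j}\end{pmatrix}\qquad(0\le k<m,\ 1\le j\le m).
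\]
This matrix is meromorphic, with period $1$ in $\tau$ and in each parameter.

\begin{lemma}\label{L:contig}
The determinant of $U(\p;\tau)$ is not identically zero. Shifting a parameter by $\tau$ multiplies $U$ on the left by a matrix that is rational in $q$ and the exponentials $e(\cdot)$ of the parameters.
\end{lemma}

\begin{proof}
Take $\p$ generic. If $D\le0$, then $H_k(u_j)/V_0(u_j)\to e(-kb_j)$ as $e(z_1)\to0$, which is a Vandermonde matrix.

If $D>0$, it suffices to show that $H_0,\dots,H_{m-1}$ are linearly independent. Suppose that $\sum c_kH_k=0$, and put $P(x):=\sum c_kx^k$ and $Y(x):=\sum c_kJ_k(u)/W(u)$. Then
\[
Y(x)=\sum_{n\ge0}P(q^nx)\frac{\prod_{0\le i<n}\cA(q^ix)}{\prod_{0\le i\le n}\cB(q^ix)}
=-\sum_{n\ge1}P(q^{-n}x)\frac{\prod_{1\le i<n}\cB(q^{-i}x)}{\prod_{1\le i\le n}\cA(q^{-i}x)}.
\]
The two sums have no common pole, so $Y$ is entire. The second tends to $0$ as $x\to\infty$. Hence $Y=0$, and $P(x)=\cB(x)Y(x)-\cA(x)Y(qx)=0$.

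Each of the shifts $z_l\mapsto z_l+\tau$, $a_i\mapsto a_i+\tau$, $b_j\mapsto b_j-\tau$ multiplies $V_k$ and $W$ by linear polynomials in $x$. The resulting terms with $k=m$ are eliminated by summing the identity $(\cB-\cA)V_0=W(u)-W(u+\tau)$. Shifting $u_j$ has no effect.
\end{proof}

From now on we evaluate $U$ at $\p=\p_0+\ve\p_1$, where $\p_0$ is a vector of torsion points. Here $\p_1$ is a vector of nonzero integers, chosen so that none of the finitely many nonzero meromorphic functions that we use vanishes identically, or is identically infinite, on this line. Identities may be checked for generic $\p$, since both sides are meromorphic.

The coefficients of $U$ then lie in $\sF$ and have a common period. Indeed, for suitable $N$, each factor $1-\zeta q^\alpha e(n\ve)$ with $\alpha\ne0$ that occurs is a unit of $\Z[e(1/N),e(\pm\ve)]((q^{1/N}))$. The factors with $\alpha=0$ have a common multiple that depends only on $\ve$. So the Laurent coefficients are linear combinations of series over $\Z[e(1/N)]$. These converge on $\HH$, and so do their Galois conjugates, which are of the same form.

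We will twice use the identity
\begin{equation}\label{E:Bez}
\left(\frac{\cA(x)\cB(y)}{\cB(x)\cA(y)}-1\right)\frac1{1-x/y}=\sum_{l=0}^{m-1}R_l(y)\frac{x^l}{\cB(x)},
\end{equation}
which defines rational functions $R_l$ such that $\cA R_l$ is a polynomial. Throughout, $y=e(v)$.

\subsection{The transformation under $S$}

We call $\p_0$ {\it separated} if $\alpha(a_i),\beta(a_i)\le-2$ and $\alpha(b_j),\beta(b_j)\ge2$ for all $i,j$, and if $\alpha(z_1),\beta(z_1)$ are sufficiently large in terms of the other parameters. Every $\p_0$ is congruent to a separated vector modulo $\Z\tau+\Z$.

\begin{lemma}\label{L:S}
If $\p_0$ is separated, then $U(\p/\tau;-1/\tau)\,U(\p;\tau)^{-1}$ has property {\rm(ii)}.
\end{lemma}

\begin{proof}
Let a tilde denote the substitution $(u,\p,\tau)\mapsto(u/\tau,\p/\tau,-1/\tau)$, and put
\[
\Phi_k(v):=\frac{\widetilde V_k(v)}{W(v)}=e(kv/\tau)\prod_le^{g(v+z_l)}\,\frac{\prod_i\sigma(v+a_i)}{\prod_j\sigma(v+b_j-1)}.
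\]
Since $\widetilde V_k$ has period $\tau$ and $W$ has period $1$,
\begin{equation}\label{E:Phi}
\Phi_k(v+\tau)=\frac{\cB(y)}{\cA(y)}\Phi_k(v),\qquad \sum_{n\ge0}\Phi_k(u-n)=\frac{\widetilde J_k(u)}{W(u)}.
\end{equation}
For $\re\tau>0$, let $\cC$ be the upward contour formed by two rays from $\frac12$. The upper ray has direction $\omega e^{5\pi i/8}$. The lower ray has direction $\omega e^{-3\pi i/8}$ if $D\ge0$, and $\omega e^{-5\pi i/8}$ if $D<0$. The poles of $\Phi_k$ and $\Phi_k/\cA$ lie in the cones $-b_j-\Z_{\ge0}\tau-\Z_{\ge0}$, which are to the left of $\cC$, and $-a_i+\Z_{\ge0}\tau+\Z_{\ge0}$, which are to the right. Define
\[
I_{kl}:=\int_\cC\Phi_k(v)R_l(y)\,dv,\qquad X_k(u):=\int\frac{\Phi_k(v)\,dv}{1-x/y}.
\]
In the second integral, $\cC$ is deformed so that in addition $u,u-1,\dots$ lie on its left and $u+1,u+2,\dots$ on its right. For $u=0$ no deformation is needed.

We first estimate $I_{kl}$ and $X_k(0)$. By \eqref{E:shift}, the arguments of $\sigma$ can be moved into the range of Lemma \ref{L:sigma}. Since $\p_0$ is separated, this only introduces polynomial factors in $y$ and $e(v/\tau)$. The quadratic part of $\log\Phi_k$ is then $-\pi iAv^2/\tau$ on the upper ray and $-\pi iDv^2/\tau$ on the lower ray. So at distance $\xi|\omega|$ from $\frac12$, the integrands are
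\[
\ll\exp\left(C\delta^{-2}+C\xi\delta^{-1}-c\,\xi^2\right).
\]
The one exception is the lower ray when $D=0$. There the factor $e(-vz_1/\tau)$ gives the bound $\exp(C\delta^{-2}-\xi\delta^{-1})$, because $\alpha(z_1)$ and $\beta(z_1)$ are large. Thus $I_{kl}$ and $X_k(0)$ are holomorphic for $\re\tau>0$ and small $\ve$, and are $\ll\exp(C\delta^{-2})$. By Cauchy's estimate they have property (ii).

Now let $0<\arg\tau<\frac\pi2$. Let $\cC'$ be obtained from $\cC$ by replacing the far part of the upper ray with a horizontal half-line going to the left, above the left-hand cones. The product formula for $\sigma$ shows that $\Phi_k$ has Gaussian decay between the two contours. For large $\im u$, let $X_k'(u)$ be the integral of $\Phi_k(v)/(1-x/y)$ over $\cC'$. It is bounded as $\im u\to\infty$. Shifting $v$ by $\tau$ and using \eqref{E:Bez} and \eqref{E:Phi}, we find
\[
W(u+\tau)X_k'(u+\tau)-W(u)X_k'(u)=\sum_lI_{kl}V_l(u).
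\]
Summing over $u+\Z_{\ge0}\tau$ gives $WX_k'=-\sum_lI_{kl}J_l$. On the other hand, the residues at $v=u,u-1,\dots$ give $X_k=X_k'+\widetilde J_k/W$. Therefore
\begin{equation}\label{E:law}
\widetilde J_k(u)=\sum_lI_{kl}J_l(u)+W(u)X_k(u),
\end{equation}
first for large $\im u$ and then for all $u$ by continuation.

We claim that $\widetilde H_k(u_j)=\sum_lI_{kl}H_l(u_j)$. If $D\le0$, put $u=-b_j$ in \eqref{E:law}. There $W$ vanishes, and the contour for $X_k$ is not pinched. If $D>0$, put $u=u_j-L\tau+L'$, and let the integers $L,L'\to\infty$ with $u$ at bounded distance from the lower ray. Then $X_k(u)$ is bounded, $W(u)\to0$, $J_l(u)\to H_l(u_j)$, and $\widetilde J_k(u)\to\widetilde H_k(u_j)$. This proves the claim.

Together with the case $u=0$ of \eqref{E:law}, we obtain
\[
\widetilde U\,U^{-1}=\begin{pmatrix}\widetilde W(0)/W(0)&0\\ \big(X_k(0)\big)_k&\big(I_{kl}\big)_{k,l}\end{pmatrix}.
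\]
The upper left entry is covered by \eqref{E:scalar}.
\end{proof}

\subsection{The transformation under $-I$}\label{S:minus}

\begin{lemma}\label{L:minus}
If $\p_0$ is separated, then $U(-\p;\tau)\,U(\p;\tau)^{-1}$ has property {\rm(iii)}.
\end{lemma}

\begin{proof}
Let $\tau=it$, with $|\ve|/t$ small. Let $V_k^-$ be obtained from $V_k$ by negating $u$ and $\p$. For $n\in\Z$ put $\Phi_{k,n}(v):=V_k^-(v-n\tau)/W(v)$, so that $\Phi_{k,n+1}(v+\tau)=\Phi_{k,n}(v)\cB(y)/\cA(y)$. Explicitly,
\[
\Phi_{k,n}(v)=e(kn\tau-kv)\prod_l\frac{\Theta(v+z_l)}{\Theta(n\tau-v-z_l)}
\prod_j\frac{\Pi(n\tau+\tau-v-b_j)}{\Pi(v+b_j)}\prod_i\frac{\Pi(v+a_i)}{\Pi(n\tau-v-a_i)},
\]
and $\Theta(w)/\Theta(n\tau-w)=(-e(\frac{n\tau}2-w))^{n-1}$. If $n<0$, we also substitute $\Pi(w)=\Theta(w)/\Pi(\tau-w)$ in every factor. In either case there are no poles on the lines $\im v=(\frac n2+\varrho)t$ with $|\varrho|\le\frac{|n|}2+1$, and on these lines
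\begin{equation}\label{E:Phin}
|\Phi_{k,n}(v)|\le Q\exp\big(2\pi nt(A_n\varrho+\alpha(z_1))+C|n|t\big).
\end{equation}
Here $A_n=A$ for $n\ge0$, $A_n=D$ for $n<0$, the constant $C$ does not depend on $z_1$, and $Q$ accounts for the remaining quotients of values of $\Pi$. We may always take $Q=e^{C/t}$. By Lemma \ref{L:real}, we may take $Q=t^{-C}$ if $|\varrho|\le1$. The same bounds hold for $\Phi_{k,n}R_l$, since division by $\cA$ only shifts the $a_i$ and introduces a monomial.

We choose one line for each $n$ as follows, where $C_1$ is a large constant.
\begin{itemize}
\item If $|n|\le C_1/t$, we take $|\varrho|\le1$, and \eqref{E:Phin} is $\ll t^{-C}$.
\item If $|n|>C_1/t$ and $A_n\ne0$, we take $\varrho$ within $1$ of $\pm n/2$, with $A_nn\varrho<0$. Then \eqref{E:Phin} is $\ll e^{-n^2t}$.
\item If $n<-C_1/t$ and $D=0$, we take $|\varrho|\le1$. Then \eqref{E:Phin} is $\ll t^{-C}e^{-|n|t}$, as $\alpha(z_1)$ is large.
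\end{itemize}
We may arrange that $\im v\ge t/4$ for $n\ge0$ and $\im v\le-t/4$ for $n<0$. Integrating from right to left over one period of these lines, define
\[
I_{kl}:=\sum_n\int\Phi_{k,n}(v)R_l(y)\,dv,\qquad X_k(u):=\sum_n\int\frac{\Phi_{k,n}(v)\,dv}{1-x/y}.
\]
In the second sum we fix an integer $n_0$, and deform the lines to pass above $u$ for $n\ge n_0$ and below $u$ for $n<n_0$. The bounds just listed, with Cauchy's estimate, show that $I_{kl}$ has property (iii), and that $X_k(0)$ does when $n_0=0$.

The derivation of \eqref{E:law} now applies, with $X_k'$ defined by placing every line below $u$. The shift of $v$ by $\tau$ is accompanied by the shift of $n$ by $1$, and the residues are the $\Phi_{k,n}(u)$ with $n\ge n_0$. We obtain
\[
\sum_{n\ge n_0}V_k^-(u-n\tau)=\sum_lI_{kl}J_l(u)+W(u)X_k(u).
\]
For $n_0=0$, the value $u=0$ gives the first column of $U(-\p;\tau)$, and if $D\le0$ the values $u=-b_j$ give the others. If $D>0$, take $u=u_j-L\tau$ and $n_0=-2L$. For $n\geq n_0$ use lines near the real axis, and for $n<n_0$ use the line through $u-\tau/2$. For fixed $t$, \eqref{E:Phin} gives $X_k(u)\ll e^{CL}$, while $W(u)\ll e^{-cL^2}$. Letting $L\to\infty$ gives the remaining columns.

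Thus $U(-\p;\tau)U(\p;\tau)^{-1}$ has the same block form as in Lemma \ref{L:S}. Its upper left entry is again covered by \eqref{E:scalar}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:cocycle}]
Consider all Laurent series $\ell U\mathbf v$ for which $U,\nu,\ell,\mathbf v$ have the stated properties. By taking direct sums and tensor products, we see that they form a $\K$-algebra.

This algebra contains $J_0(0)$ for any $\p_0$. To see this, note that $\Gamma$ acts on the classes of torsion vectors modulo $\Z\tau+\Z$ by $\p_0(\tau)\mapsto(c\tau+d)\p_0(\gamma\tau)$. The orbit of $\p_0$ is finite, and some $\Gamma(N)$ acts trivially on it. Let $U$ be the direct sum of the matrices $U(\p_0'+\ve\p_1;\tau)$ over representatives $\p_0'$ of the orbit. Let $\nu$ permute the blocks accordingly, and let $\mathbf v$ be the sum of their first basis vectors. Then (i), (ii), and (iii) follow from Lemmas \ref{L:contig}, \ref{L:S}, and \ref{L:minus}. The rational matrices of Lemma \ref{L:contig}, evaluated at $\tau$ or $-1/\tau$, allow us to pass to separated representatives.

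The same construction and \eqref{E:scalar} show that the algebra contains $\Pi(p+n\ve)^{\pm1}$ for every torsion point $p$. Hence it contains
\[
\frac{J_0(0)}{V_0(0)}=\sum_{n\ge0}\left((-1)^nq^{\frac{n(n-1)}2}\right)^Ae\Big(n\sum_lz_l\Big)\frac{\prod_i(e(a_i))_n}{\prod_j(qe(b_j))_n}.
\]
Finally, split \eqref{E:Euler} into residue classes modulo a sufficiently divisible integer, and factor the ratio of consecutive terms into linear factors. This writes \eqref{E:Euler} as a $\K$-linear combination of values of such sums at $\ve=0$.
\end{proof}

\section{Modular representations with integral expansions}\label{S:integral}

Call a finite-dimensional space $V\subset\sM$ {\it admissible} if it is stable under $\tau\mapsto\gamma\tau$ for all $\gamma\in\Gamma$, and its elements are finite sums of terms $q^\mu\tau^ig$ with $\mu\in\C$, $i\ge0$, and $g\in\sF$. Let $(\rho(\gamma)v)(\tau):=v(\gamma^{-1}\tau)$. In this section we prove the following auxiliary result.

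\begin{proposition}\label{P:poly}
If $V$ is admissible, then $\rho$ agrees on some $\Gamma(N)$ with a polynomial representation of $\SL_2(\C)$.
\end{proposition}

We deduce this from the theorem of Calegari, Dimitrov, and Tang \cite[Section 7.3]{CDT}, which we use in the following form. {\it Let a holomorphic vector-valued modular form of even weight for $\Gamma$ have $\rho(T)$ of finite order. If its components have rational Fourier coefficients with bounded denominators, then they are modular forms on a congruence subgroup.} The case with logarithms is raised as a question in \cite[Section 7.4]{CDT}, so we supply the additional argument that our setting requires.

\subsection{Reduction modulo primes}

Let $\theta:=q\frac d{dq}$, $\sR_\Q:=\Q\otimes\Z((q))$, and $\sR:=\C\otimes\Z((q))$.

\begin{lemma}\label{L:simple}
A nonzero ideal of $\sR$ that is stable under $\theta$ is the unit ideal.
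\end{lemma}

\begin{proof}
We first treat $\sR_\Q$. The ring $\Z[[q]]$ is factorial of dimension two, and its maximal ideals contain $q$. Hence $\sR_\Q$ is a principal ideal domain. Suppose that $(b)$ is stable, where $b\in\Z[[q]]$ and $b(0)\ne0$. Then $\theta b/b\in\sR_\Q$, so $b$ has no zero in any $p$-adic open unit disc. By the Newton polygon, $b/b(0)\in1+q\Z[[q]]$, and $b$ is a unit.

In a stable ideal of $\sR$, choose a nonzero element $\sum c_ib_i$, with $c_i\in\C$ and $b_i\in\sR_\Q$, that has as few terms as possible. For these $c_i$, the possible $b_1$ form a stable ideal of $\sR_\Q$, so we may take $b_1=1$. Applying $\theta$ gives a shorter element, which must vanish. Thus our element is a nonzero constant.
\end{proof}

Let $V$ be admissible, with basis $v_1,\dots,v_d$. Let $j$ be the modular invariant, $h:=\theta j$, and $\partial:=h^{-1}\theta=d/dj$. The Wronskian matrix $G:=(\partial^iv_l)$ satisfies $G(\gamma^{-1}\tau)=G(\tau)\rho(\gamma)$. We can write $G=Yq^L$, where $L$ is constant and $Y$ has entries in $\sF$ of period $1$. Moreover, $\partial G=BG$ with $B$ over $\C(j)$. Let $c(j)$ be a monic common denominator of $B$.

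We have $\theta Y=hBY-YL$. So the $b\in\sR$ for which $bY$ has entries in $\sR[1/c]$ form a nonzero stable ideal. By Lemma \ref{L:simple}, $Y$ has entries in $\sR[1/c]$, and the same argument applies to $Y^{-1}$. All of our data, including the eigenvalues of $L$, are therefore defined over a finitely generated subring of $\C$. We reduce modulo its maximal ideals, writing $k$ for the residue field and $p$ for its characteristic, which we take to be large.

Define $B_p$ by $\partial^pG=B_pG$. Its entries are rational functions of $j$ of degree $O(p)$. Let $\sN$ be the nilpotent part of $L$, and put $Z:=Y\sN Y^{-1}=G\sN G^{-1}$.

\begin{lemma}\label{L:modp}
The eigenvalues of $L$ are rational, and $Z\equiv-h^pB_p$. If the entries of $Z$ are algebraic over $\C(j)$, then $\sN=0$.
\end{lemma}

\begin{proof}
On $k((q))$ we have $\theta^p=\theta$ and $\partial^p=0$. The $p$-curvature of the connection $Y\mapsto\theta Y+YL$ is $p$-linear in the derivation \cite[Section 5]{Katz}. Comparing its values at $\theta$ and $\partial$ gives
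\[
Y(L^p-L)Y^{-1}\equiv h^pB_p.
\]
By \cite{SD}, $E_{p-1}\equiv1$, and congruent nonzero modular forms have congruent weights modulo $p-1$. Since $h$ has weight $2$, it follows that $h^n\in k(j)$ if and only if $(p-1)\mid2n$. By Kummer theory, for $1\le n\le d$ a nonzero element of $h^{np}k(j)$ has degree at least $(p-1)/2d$ over $k(j)$.

The trace of $(L^p-L)^n$ is a constant in $h^{np}k(j)$, so it vanishes for $1\le n\le d$. Thus every eigenvalue $\mu$ of $L$ satisfies $\mu^p\equiv\mu$ modulo every maximal ideal of large characteristic. This forces $\mu$ to be algebraic, and then rational by Chebotarev's theorem. Hence $L^p-L\equiv-\sN$. Finally, a nonzero algebraic entry of $Z$ would have nonzero reductions of bounded degree over $k(j)$ for arbitrarily large $p$, which is impossible.
\end{proof}

We may now descend to $\Q$. After multiplying $V$ by a power of $c$, it consists of sums of terms $q^\mu(\log q)^ig$ with $\mu\in\Q$ and $g\in\sR$. An automorphism of $\C$, acting on the coefficients of the $g$, preserves $\sF$. It carries $V$ to the full solution space of the conjugate differential equation over $\C(j)$, which is again admissible. The sum of all the conjugates is finite-dimensional, because each element of $\sR$ has its coefficients in a finite-dimensional $\Q$-space.

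Replacing $V$ by this sum, we may assume that $Y$, $L$, and $B$ are defined over $\Q$. The poles of $G$ and $Z$ in $\HH$ have bounded order and lie over finitely many algebraic values of $j$. They can therefore be cleared by a polynomial in $\Z[j]$. In particular, after multiplying by a power of $\Delta$, the theorem of \cite{CDT} shows that
\begin{equation}\label{E:CDT}
\text{if }\sN=0,\text{ then }\rho\text{ is trivial on some }\Gamma(N).
\end{equation}

\subsection{An auxiliary function}

Put $F:=E_4E_6/\Delta$, which has weight $-2$.

\begin{lemma}\label{L:alg}
The entries of $FZ$ are algebraic over $\C(j,FE_2)$.
\end{lemma}

\begin{proof}
Let $g_1$ be an entry of $FZ$, multiplied by a polynomial in $j$ so that it lies in $\Z((q))$ and is holomorphic on $\HH$. Let $g_2:=FE_2$. By Lemma \ref{L:modp} and the congruences $E_{p-1}\equiv1$ and $E_{p+1}\equiv E_2$, both series are congruent modulo every large prime $p$ to rational functions of $j$ of degree $O(p)$.

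Fix a large integer $M$, and let $K\to\infty$. Consider
\[
\Psi=\Delta^K\sum_{i<K}\ \sum_{r,s<M}c_{irs}\,j^ig_1^rg_2^s\qquad(c_{irs}\in\Z).
\]
Cauchy's estimate on $|q|=e^{-1/M^2}$ bounds the $n$-th coefficient of each $\Delta^Kj^ig_1^rg_2^s$ by $\exp(CK\log M+n/M^2)$. By Siegel's lemma there are $c_{irs}$, not all zero and of size at most $\exp(CK\log M)$, such that $\Psi$ vanishes to order at least $KM^2/3$.

Suppose that $\Psi\ne0$, and let $n$ be its order. Its leading coefficient is then at most $\exp(Cn\log M/M^2)$. Modulo $p$, the series $\Psi/\Delta^K$ is a rational function of $j$ of degree at most $K+CMp$, and it vanishes at $\infty$ to order at least $n-K$. So it is zero for all primes with $p_0<p<n/(2CM)$. By Chebyshev's estimate, the leading coefficient of $\Psi$ is at least $\exp(cn/M)$. The constants do not depend on $M$, so this is a contradiction. Hence $\Psi=0$. Since $j$ and $g_2$ are algebraically independent, the lemma follows.
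\end{proof}

\begin{proof}[Proof of Proposition \ref{P:poly}]
Let $H$ be the Zariski closure of $\{(\rho(\gamma),\gamma)\}$ in $\GL(V)\times\SL_2(\C)$, and let $K$ be the kernel of its projection onto $\SL_2(\C)$. Denote their Lie algebras by $\mathfrak h$ and $\mathfrak k$.

Evaluate the relations of Lemma \ref{L:alg} at $\gamma^{-1}\tau$. We have $Z(\gamma^{-1}\tau)=G\rho(\gamma)\sN\rho(\gamma)^{-1}G^{-1}$, and $F$ and $E_2$ transform by rational functions of the entries of $\gamma$. The relations therefore extend to $H$. Restricting to $K$, we see that $\sN$ has only finitely many conjugates under $K$, so it commutes with $\mathfrak k$.

Let $\mathfrak c$ be the centralizer of $\mathfrak k$ in $\mathfrak h$, which is an $H$-stable ideal. Choose $N$ so that $\rho(T^N)$ is unipotent. Then $\mathfrak c$ contains $\log(\rho(T^N),T^N)$, so it maps onto $\mathfrak{sl}_2$. The kernel $\mathfrak c\cap\mathfrak k$ is central in $\mathfrak c$. Thus $[\mathfrak c,\mathfrak c]$ is $H$-stable and maps isomorphically onto $\mathfrak{sl}_2$. It defines a polynomial representation $\rho_1$ of $\SL_2(\C)$ on $V$ that commutes with $K$. We obtain $\rho=\rho_0\rho_1$, where $\rho_0$ is a representation of $\Gamma$ with values in $K$. Furthermore, $\log\rho_0(T^N)$ lies in $\mathfrak c\cap\mathfrak k$, so it has finitely many conjugates under $\rho_0(\Gamma)$.

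It remains to show that $\rho_0$ is trivial on a congruence subgroup. Write $V=\bigoplus V_n\otimes\mathrm{Sym}^n$, with $\rho_0$ acting on the $V_n$. The space $P_n$ of functions $\eta^{2n}P(\tau)$ with $\deg P\le n$ is $\mathrm{Sym}^n$ twisted by a character of level dividing $12$. So $V\otimes P_n$ contains the corresponding twist of $V_n$. The maps $v\otimes w\mapsto w\,\partial^iv$ for $0\le i<d$ are equivariant, and they are jointly injective because $\det G\ne0$.

The image of the twist of $V_n$ under each of these maps is admissible. Its matrix $Z$ has finitely many translates under $\Gamma$, so it is algebraic over $\C(j)$. Lemma \ref{L:modp} and \eqref{E:CDT} show that a congruence subgroup acts trivially on each image, and hence on $V_n$.
\end{proof}

\section{Closed singularities and the proofs of Theorems \ref{T:main} and \ref{T:finite}}\label{S:proof}

Throughout this section $f\in\sE$ is closed, and $U,\nu,\ell,\mathbf v,\Omega_\gamma$ are as in Proposition \ref{P:cocycle}. We enlarge $N$ whenever it is convenient. We first interpret the singularities of $f$ as linear functionals, and then show that these span a finite-dimensional representation to which Proposition \ref{P:poly} applies.

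\subsection{Preliminary lemmas}

We say that $\gamma$ is {\it positive at} $x\in\Q$ if $cx+d>0$.

\begin{lemma}\label{L:extend}
If $\gamma$ is positive at $x$, then the coefficients of $\Omega_\gamma$ continue meromorphically across $x$. If $c(\gamma)>0$, then they lie in $\sK$.
\end{lemma}

\begin{proof}
Regard a positive pair $(\gamma,x)$ as an arrow from $x$ to $\gamma x$. By the cocycle relation, the arrows with the first property are closed under composition and inversion. They include $(T,x)$ for all $x$, and $(S,x)$ for $x>0$. By the Euclidean algorithm, these connect every rational number to $1$. The arrows from $1$ to itself are the powers of $T^2S$. This proves the first claim.

If $c(\gamma)>0$, then $\delta:=\gamma S^{-1}$ is positive at $0$. So $\Omega_\gamma=(\Omega_\delta\circ S)\Omega_S$, where the first factor is meromorphic at $\infty$.
\end{proof}

\begin{lemma}\label{L:periodic}
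An element of $\sK$ with period $N$ lies in $\C(q^{1/N})$.
\end{lemma}

\begin{proof}
Such an element $g_1/g_2$ extends to a meromorphic function of $q^{1/N}\in\C^\times$, which we may assume is nonconstant. For $w\in\C$, Carleman's formula in the half-plane shows that $\sum\re(1/\tau)\le C\log R+O_w(1)$, where $\tau$ runs over the zeros of $g_1-wg_2$ with $|\tau|<R$ and $C$ does not depend on $w$. Each preimage of $w$ in $\C^\times$ contributes $N^{-1}\log R+O(1)$ to this sum. So every value is taken finitely often, and Picard's theorem shows that the function is rational.
\end{proof}

\begin{lemma}\label{L:sector}
Let $\Gamma$ act semilinearly on a vector space, and let subspaces $E_v$ be attached equivariantly to the primitive vectors $v\in\Z^2$. For an open sector $\Sigma\subset\R^2$, put $E_\Sigma:=\sum_{v\in\Sigma}E_v$. If one $E_\Sigma$ is finite-dimensional, then all of them are equal.
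\end{lemma}

\begin{proof}
Choose $\Sigma$ with $\dim E_\Sigma$ minimal. Every open subsector has the same span, and the same is true for each translate of $\Sigma$. Hence overlapping translates have the same span. The translates cover the circle of directions, because every $\Gamma$-orbit in it is dense. The lemma follows by connectedness.
\end{proof}

We next sort the terms of \eqref{E:closed}. Let $c_x>0$ be the denominator of $x$, and write $\tau=x+it$, with $t$ now complex. For $\re\mu>0$ and $\kappa\in\{0,\frac12\}$, a function has {\it type $(\mu,\kappa)$ at $x$} if it equals $t^{-\kappa}\exp(2\pi\mu/c_x^2t)$ times a function that is meromorphic at $x$. Let $P_x^{\mu,\kappa}(\tau)$ be the sum of the terms of this type in \eqref{E:closed}. It is holomorphic on $\HH$.

\begin{lemma}\label{L:asymp}
Let $\tau=x+it$ with $t\to0^+$.
\begin{enumerate}
\item If a finite sum of functions of distinct types at $x$ is $O(t^{-C})$, then each of them vanishes.
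\item If $\gamma$ is positive at $x$, then $P^{\mu,\kappa}_{\gamma x}\circ\gamma$ has type $(\mu,\kappa)$ at $x$, and
\[
f(\gamma\tau)=\sum_{\mu,\kappa}P^{\mu,\kappa}_{\gamma x}(\gamma\tau)+O\left(t^{-C}\right).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), retain the terms with the largest $\re\mu$, and among them the leading power of $t$. What remains is a nonzero trigonometric sum in $1/t$, which does not tend to zero.

For (2), put $J:=cx+d$. Then $c_{\gamma x}=Jc_x$ and $i/(\gamma\tau-\gamma x)=J^2/t+icJ$, which gives the statement about types. Estimating \eqref{E:Euler} term by term shows that $f\ll\exp(C/\im\tau)$ near the real axis. So the error in \eqref{E:closed} at $\gamma x$, viewed as a function of $w=i/(\tau-\gamma x)$, has exponential type for $|\arg w|\le\frac\pi4$. It has polynomial growth on the positive axis. Multiply it by $w^{-C}e^{\pm iCw}$ and apply the Phragm\'en--Lindel\"of principle in the two halves of this sector. This gives polynomial growth on every horizontal half-line, as required.
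\end{proof}

\subsection{Singularities as linear functionals}

The group $\Gamma$ acts on rows $\lambda\in\sM((\ve))^n$ by $\lambda|\gamma:=(\lambda\circ\gamma)\Omega_\gamma$. Put $\ell_\gamma:=\ell|\gamma$. Then
\begin{equation}\label{E:rows}
(\lambda|\gamma)\,U=\big((\lambda U)\circ\gamma\big)\nu(\gamma),\qquad \ell_\gamma U\mathbf v=f(\gamma\tau)+O(\ve).
\end{equation}
In particular, the orders of the $\ell_\gamma$ in $\ve$ are bounded below. Choose $m_1,m_2,m_3$ such that
\[
\lambda=O(\ve^{m_3})\ \Longrightarrow\ \lambda U=O(\ve^{m_2})\ \Longrightarrow\ \lambda=O(\ve^{m_1})\ \Longrightarrow\ \lambda U=O(\ve).
\]
Let $\sL$ be the $\sM$-span of the $\ell_\gamma$, modulo the rows with $\lambda U=O(\ve^{m_2})$. It is finite-dimensional, and $\Gamma$ acts on it semilinearly. By Lemma \ref{L:sector}, it is spanned by the $\ell_\gamma$ for which the bottom row of $\gamma$ lies in any given open sector.

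Fix a type $(\mu,\kappa)$ and omit it from the notation. We claim that for each $x\in\Q$ there is an $\sM$-linear map $\varphi_x:\sL\to\sM$, depending only on rows modulo $\ve^{m_1}$, such that
\[
\varphi_x(\ell_\gamma)=P_{\gamma x}\circ\gamma\qquad\text{whenever $\gamma$ is positive at }x.
\]
Indeed, by Lemma \ref{L:extend}, the relations $\sum g_i\ell_{\gamma_i}=O(\ve^{m_1})$ among such rows are spanned by relations in which the $g_i$ are meromorphic at $x$. For these, \eqref{E:rows} gives $\sum g_i\,f\circ\gamma_i=0$. Lemma \ref{L:asymp} then gives $\sum g_i\,P_{\gamma_ix}\circ\gamma_i=0$, which proves the claim.

The group acts on functionals by $(\delta\xi)(\lambda):=\xi(\lambda|\delta)\circ\delta^{-1}$. If $\delta$ is positive at $x$, then $\delta\varphi_x=\varphi_{\delta x}$. Putting $\varphi:=S^{-1}\varphi_0$, we therefore have
\begin{equation}\label{E:phi}
\gamma\varphi=\varphi_{\gamma\infty}\quad\text{if }c(\gamma)>0,\qquad T\varphi=\varphi.
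\end{equation}
Only finitely many types have $\varphi\ne0$, since $\varphi_0$ is determined by its values on a basis of $\sL$. We consider only these types.

To remove the exponential, put $\chi:=q^\mu\eta^{2\kappa}\varphi$, which is an eigenvector of $T$. If $c=c(\gamma)>0$ and $\tau=\gamma\infty+it$, then $\gamma^{-1}\tau=-d/c+i/c^2t$. By the definition of a closed series, it follows that $(\gamma\chi)(\ell)=\eta^{2\kappa}p_\gamma$, where $p_\gamma$ is meromorphic on $\C$ with no pole other than $\gamma\infty$. Write $\langle\xi,\delta\rangle:=\xi(\ell_\delta)/\eta(\delta\tau)^{2\kappa}$. Then
\begin{equation}\label{E:pair}
\langle\gamma\chi,\delta\rangle=p_{\delta\gamma}\circ\delta\qquad\text{if }c(\delta\gamma)>0.
\end{equation}
This function is meromorphic on $\mathbb P^1\setminus\{\delta^{-1}\infty\}$, with no pole other than $\gamma\infty$.

\begin{lemma}\label{L:rational}
The $\C(\tau)$-span of the $\gamma\chi$ has a finite basis $\xi_i=\gamma_i\chi$.
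\end{lemma}

\begin{proof}
Choose two bases $\{\ell_\delta:\delta\in\mathcal D_1\}$ and $\{\ell_\delta:\delta\in\mathcal D_2\}$ of $\sL$, with bottom rows in two disjoint sectors of the half-plane $d>0$. The two sets of points $\delta^{-1}\infty$ are then disjoint. Consider the $\gamma$ whose first column lies in a narrow sector around $(0,1)$. For these, \eqref{E:pair} holds for all $\delta\in\mathcal D_1\cup\mathcal D_2$.

Among these $\gamma\chi$, choose a maximal family $\xi_i=\gamma_i\chi$ that is independent over $\sM$, and write any other as $\sum g_i\xi_i$. Cramer's rule, applied to either basis, shows that $g_i$ is meromorphic on $\mathbb P^1$ away from the corresponding points $\delta^{-1}\infty$. Since the two sets are disjoint, $g_i$ is rational. Now apply Lemma \ref{L:sector} over $\C(\tau)$.
\end{proof}

The next step shows that $\gamma$ and $-\gamma$ give the same singularity. This is what separates mock modular behavior from that of false theta functions, and it is the only place where we use property (iii).

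\begin{lemma}\label{L:even}
We have $(-I)\varphi=\varphi$.
\end{lemma}

\begin{proof}
Let $\delta\in\mathcal D_1$. The coefficients of $\ell_{-\delta}=\ell_\delta(\tau,-\ve)\,\Omega_{-I}$ are moderate. By Cramer's rule,
\[
\ell_{-\delta}=\sum_{\gamma\in\mathcal D_1}g_\gamma\ell_\gamma+O(\ve^{m_1})
\]
with moderate $g_\gamma$. By \eqref{E:rows} and Lemma \ref{L:asymp}, on $\tau=it$ we obtain
\[
f(\delta\tau)=\sum_\gamma g_\gamma f(\gamma\tau)=\sum_{\mu,\kappa}\varphi_0^{\mu,\kappa}(\ell_{-\delta})+O\left(t^{-C}\right).
\]
Lemma \ref{L:rational} and \eqref{E:pair} show that $\langle(-S)\chi,\delta\rangle$ is meromorphic at $0$. This says exactly that $\varphi_0^{\mu,\kappa}(\ell_{-\delta})$ has type $(\mu,\kappa)$ at $0$. Comparing with Lemma \ref{L:asymp}, we conclude that $\varphi_0(\ell_{-\delta})=\varphi_0(\ell_\delta)$ for each type. Since these $\ell_\delta$ span $\sL$, the element $-I$ fixes $\varphi_0$, and hence also $\varphi$.
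\end{proof}

\begin{lemma}\label{L:finite}
There is $k\in\kappa+\Z$ such that the translates of $q^\mu\eta^{2k}\varphi$ span a finite-dimensional complex vector space $V$, and $\eta^{-2k}\xi(\ell)$ is entire for every $\xi\in V$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:even}, the line $\C\gamma\chi$ depends only on $\gamma\infty$. So the description of the poles after \eqref{E:pair} holds whenever $\gamma\infty\ne\delta^{-1}\infty$. Write $\gamma\chi=\sum g_{\gamma,i}\,\xi_i$ with $g_{\gamma,i}\in\C(\tau)$.

Cover $\mathbb P^1$ by two compact sets that avoid the points $\delta^{-1}\infty$ for $\mathcal D_1$ and $\mathcal D_2$, respectively, and apply Cramer's rule on each. This gives an effective divisor $\mathfrak d$, independent of $\gamma$, that bounds the poles of $g_{\gamma,i}$ away from $\gamma\infty$. We enlarge $\mathfrak d$ so that it also covers the finitely many lines with $\gamma\infty=\delta^{-1}\infty$, and so that its support contains $\infty$ and all the $\gamma_i\infty$.

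To bound the pole at $\gamma\infty$, fix $x_0=\gamma_0\infty$ outside the support of $\mathfrak d$. Let $M\ge0$ bound the orders of the poles of the $g_{\gamma_0,i}$ at $x_0$. If $x=\gamma\infty$ also lies outside the support, and $\delta:=\gamma\gamma_0^{-1}$, then
\[
\gamma\chi=\sum_i\big(g_{\gamma_0,i}\circ\delta^{-1}\big)\,\delta\gamma_i\chi.
\]
Since $\delta\gamma_i\infty\ne x$, the coordinates of $\delta\gamma_i\chi$ are regular at $x$. So the $g_{\gamma,i}$ have poles of order at most $M$ at $x$.

Put $k:=\kappa+M$. Then $\gamma(\eta^{2M}\chi)$ is a constant multiple of $\eta^{2M}(\tau-x)^M\gamma\chi$. The rational functions $(\tau-x)^Mg_{\gamma,i}$ have poles bounded by $\mathfrak d+M(\infty)$, so these translates span a finite-dimensional space. Moreover, $(\tau-x)^Mp_\gamma=\sum(\tau-x)^Mg_{\gamma,i}\,p_{\gamma_i}$ is regular at $x$, and hence entire. By Lemma \ref{L:sector}, these translates span $V$.
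\end{proof}

\subsection{The congruence property}

\begin{proposition}\label{P:V}
The action of some $\Gamma(N)$ on $V$ extends to a polynomial representation of $\SL_2(\C)$. Furthermore, $\mu\in\Q$, and $\eta^{-2k}\xi(\ell)\in\C[\tau,q^{\pm1/N}]$ for all $\xi\in V$.
\end{proposition}

\begin{proof}
Consider the $\sK$-span of the rows $\ell_\delta$ with $c(\delta)>0$, truncated modulo $\ve^{m_3}$. By Lemma \ref{L:extend} these rows have coefficients in $\sK$. Since $\Omega_{T^N}=I$, their span is stable under $\tau\mapsto\tau+N$. Its reduced echelon basis $\lambda_1,\lambda_2,\dots$ is therefore periodic, and has coefficients in $\K$ by Lemma \ref{L:periodic}. The $\lambda_j$ span $\sL$.

Let $\xi\in V$ and $c(\delta)>0$. Then $\xi(\ell_\delta)=(\delta\xi)(\ell)\circ\delta$. By Lemma \ref{L:finite}, $\eta^{-2k}\xi(\ell_\delta)$ is $(c\tau+d)^k$ times a function that is holomorphic at $\infty$, so it lies in $\sK$. For each $j$, the functions $\eta^{-2k}\xi(\lambda_j)$ with $\xi\in V$ thus form a finite-dimensional subspace of $\sK$, which is stable under $\tau\mapsto\tau+N$. A basis of it can be written as a periodic vector times $q^L$ for a constant matrix $L$. By Lemma \ref{L:periodic},
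\begin{equation}\label{E:values}
\eta^{-2k}\xi(\lambda_j)\in\sum_{\alpha\in\C}q^\alpha\,\K[\tau].
\end{equation}

For $i<m_2$ and $1\le r\le n$, consider the functional that sends $\lambda$ to $\eta^{-2i}$ times the coefficient of $\ve^i$ in the $r$-th entry of $\lambda U$. These functionals span the dual of $\sL$ over $\sM$, and they take values in $\sF$ on the $\lambda_j$. By \eqref{E:rows}, their complex span is stable under $\Gamma$, and a congruence subgroup acts trivially on it. Choose an $\sM$-basis $e_1,\dots,e_d$ among them.

Let $V'\subset\sM$ be spanned by the coordinates of all $\xi\in V$ with respect to the finitely many bases $\gamma e_1,\dots,\gamma e_d$. Then $V'$ is finite-dimensional and stable under $\Gamma$. It is admissible by \eqref{E:values} and Cramer's rule. Taking coordinates embeds $V$ in $(V')^d$, equivariantly for a congruence subgroup. The first claim now follows from Proposition \ref{P:poly}.

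In particular, $T^N$ is unipotent on $V$. Since $e(-\mu)$ is an eigenvalue of $T$, we have $\mu\in\Q$. Finally, $\ell$ is congruent modulo $\ve^{m_1}$ to a linear combination of the $\lambda_j$. We may take this combination over $\K$, since all of these rows are defined over $\K$. Hence $\eta^{-2k}\xi(\ell)\in\sK$. By unipotence, it is a polynomial in $\tau$ whose coefficients are periodic, entire, and in $\sK$. They are Laurent polynomials in $q^{1/N}$ by Lemma \ref{L:periodic}.
\end{proof}

\subsection{Construction of the mock modular forms}

We use two standard facts about harmonic Maass forms of weight $w\in\frac12\Z$ on $\Gamma(N)$, where $24\mid N$, with the multiplier of $\eta^{2w}$ and with cuspidal shadow \cite{BFOR,BF}.

First, the terms with negative exponents in the expansions at the cusps can be prescribed arbitrarily. For $w\ge2$ this can be done with weakly holomorphic forms. For $w<2$, Serre duality identifies the obstructions with the dual of the cusp forms of weight $2-w$, and all of them are realized because every cusp form is a shadow \cite[Theorem 3.7 and Proposition 3.11]{BF}. Second, the non-holomorphic part is $O((\im\tau)^{-C})$ as $\im\tau\to0$, since it is an Eichler integral of a cusp form.

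\begin{proof}[Proof of Theorem \ref{T:main}]
The transformation laws and the second fact show that each function $q^bE_2^iM$ is closed. This proves one direction.

For the converse, fix a type, and for $\gamma\in\Gamma$ put $\tau':=\gamma^{-1}\tau$ and $J:=a-c\tau$. Proposition \ref{P:V} gives
\begin{equation}\label{E:shape}
(\gamma\varphi)(\ell)=e(-\mu\tau')\left(\frac{\eta(\tau)}{\eta(\tau')}\right)^{2k}\sum_bq^bQ_b(\gamma,\tau),
\end{equation}
where $b$ runs over a fixed finite subset of $\frac1N\Z$. On each coset of $\Gamma(N)$, the function $Q_b$ is a polynomial in $\tau$ and the entries of $\gamma$. By \eqref{E:phi} and Lemma \ref{L:even}, the left side depends only on $x=\gamma\infty$, and it equals $P_x$ if $x\ne\infty$.

Since $T^N$ fixes $\ell$ and $q^\mu\eta^{2k}\varphi$, we have
\[
Q_b(\gamma T^n,\tau)=Q_b(\gamma,\tau)=Q_b(T^n\gamma,\tau+n)
\]
for $n\in N\Z$. By Zariski density, these polynomial identities hold for all $n\in\C$. The first shows that $Q_b$ depends only on $a$, $c$, and $\tau$. The second, with $n=-\tau$, shows that it is a polynomial in $c$ and $J$.

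Up to a constant that depends on $\gamma$ modulo $12$, $J$ equals $(\eta(\tau')/\eta(\tau))^2$. Thus \eqref{E:shape} is a finite sum of terms
\begin{equation}\label{E:terms}
C_\gamma\,q^b\left(\frac cJ\right)^i\left(\frac{\eta(\tau)}{\eta(\tau')}\right)^{2w}e(-\mu\tau'),
\end{equation}
indexed by $(b,i,w)$, in which $C_\gamma$ depends only on $\gamma$ modulo $N$. Each term separately depends only on $\gamma\infty$. To see this, compare \eqref{E:shape} for $\gamma$ and $\pm\gamma T$ as polynomials in $c$ and $J$.

The transformation law of $E_2$ reads
\[
\frac cJ=\frac{\pi i}6\left(E_2(\tau)-J^{-2}E_2(\tau')\right).
\]
Substituting this into \eqref{E:terms} and summing over the finitely many types, we obtain
\[
\sum_{\mu,\kappa}P_{\gamma\infty}^{\mu,\kappa}(\tau)=\sum_{b,i,w}q^bE_2(\tau)^i\left(\frac{\eta(\tau)}{\eta(\tau')}\right)^{2w}F_{b,i,w,\gamma}(\tau')\qquad(\gamma\infty\neq\infty).
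\]
Here $F_{b,i,w,\gamma}$ is a convergent Laurent series in $e(\tau'/N)$, defined for every $\gamma\in\Gamma$. It depends only on $\gamma$ modulo $N$, and each summand on the right depends only on $\gamma\infty$.

For fixed $(b,i,w)$, the functions $(\eta(\tau)/\eta(\tau'))^{2w}F_{b,i,w,\gamma}(\tau')$ therefore form a consistent set of expansions of weight $w$ at the cusps of $\Gamma(N)$. Let $M_{b,i,w}$ be the holomorphic part of a harmonic Maass form with the same terms of negative exponent. The remaining terms, the non-holomorphic parts, and $E_2$ are all $O(t^{-C})$ at $\tau=x+it$. Hence $f-\sum q^bE_2^iM_{b,i,w}$ is tame. The exponents in \eqref{E:closed} are the numbers $2\pi\mu/c_x^2$, and $\mu$ is a positive rational number by Proposition \ref{P:V}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:finite}]
The hypothesis implies that $f$ is closed, so the preceding proof applies. At $x=\gamma\infty$, the singular part of $f$ is that of one of the given functions $q^bG$. It is therefore a sum of terms $q^bJ^{-w}e(-\mu\tau')$ whose coefficients are bounded independently of $\gamma$, because each $G$ has finitely many expansions at the cusps.

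By Lemma \ref{L:asymp} (1), this sum agrees type by type with \eqref{E:shape}. So on each coset of $\Gamma(N)$, the coefficient of each power of $J$ in $Q_b$ is a bounded polynomial in $c$, and hence constant. Only $i=0$ occurs in \eqref{E:terms}, and no power of $E_2$ is introduced.
\end{proof}

\end{document}
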